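\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{cite}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title{Shortest Vertex-Disjoint Paths in Directed Planar Graphs\\ with a Fixed Number of Source-Sink Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of joining $k$ given source-sink pairs in a directed planar graph by vertex-disjoint paths of minimum total length. We give a deterministic algorithm that runs in polynomial time for every fixed $k$. The lengths are arbitrary non-negative integers written in binary, and the terminals may lie anywhere in the graph. This is the minimum-cost version of Schrijver's 1994 theorem on disjoint paths in directed planar graphs. Earlier polynomial-time algorithms required the terminals to lie on one or two faces in a particular pattern, or the graph to be acyclic. The general problem was open even for $k=2$.
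\end{abstract}

\section{Introduction}
Many routing problems ask for paths that share no vertices, and many of the networks involved are planar. One layer of a circuit and a system of one-way streets are two examples. In the language of flows, such paths form an integer flow in a network whose vertices have unit capacity.

Wang~\cite{W18} showed that a maximum flow of this kind can be found in near-linear time in a directed planar graph with a bounded number of sources and sinks. He also treated larger integer capacities, and Enoch et al.~\cite{EFMM21} improved that algorithm. Interior point methods now handle any number of terminals, as well as polynomially bounded costs, in almost-linear time~\cite{CKL25}. In all of these results, any source may be joined to any sink.

In this paper each source has its own sink. We are given a directed planar graph with non-negative arc lengths and pairs $(s_1,t_1),\dots,(s_k,t_k)$. A {\em linkage} is a set of vertex-disjoint directed paths, one from $s_i$ to $t_i$ for each $i$. The {\em min-sum disjoint paths problem} asks for a linkage of minimum total length.

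Deciding whether a linkage exists is NP-hard in general directed graphs when $k=2$~\cite{FHW80}, and in planar graphs when $k$ is part of the input~\cite{L75}. Schrijver~\cite{S94} proved that it takes polynomial time in directed planar graphs when $k$ is fixed, and Cygan et al.~\cite{CMPP13} gave a fixed-parameter algorithm. Neither algorithm minimizes length.

Work on the min-sum problem has concentrated on special cases. For fixed $k$, acyclic graphs can be handled by the method of~\cite{FHW80}. Colin de Verdi\`ere and Schrijver~\cite{CS11} solved the directed planar case with all sources on one face and all sinks on another. For undirected graphs, there are algorithms for two pairs~\cite{BH19}, for grids~\cite{MMPS24}, and for planar graphs with all terminals on one face~\cite{KS10,BNZ15,DIKM18}. The directed planar problem has been posed as open for $k=2$, even with all terminals on one face~\cite{KS10,BNZ15}. So has the undirected planar problem for $k=3$~\cite{PSW25}. A different problem requires each path to be a shortest path by itself. For fixed $k$, it can be solved in polynomial time in directed planar graphs~\cite{BK17} and, by recent work, in all directed graphs with positive lengths~\cite{CQW26,A26}. These results do not apply when the paths must make detours to avoid one another.

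\begin{theorem}\label{T:main}
For every fixed $k$, there is a deterministic polynomial-time algorithm that, given a directed planar graph with non-negative integer arc lengths and $k$ source-sink pairs, finds a linkage of minimum total length or reports that no linkage exists.
\end{theorem}

The theorem also covers vertex costs, which can be moved onto incoming arcs, and undirected edges, which can be replaced by pairs of arcs.

The proof shows that the space between the paths of the optimal linkage $P$ is easy to travel through. We compute a polynomial-size family of paths such that any two vertices are joined by a bounded number of its members, each of which either avoids $P$ or lies in $P$. Dynamic programming over regions bounded by such paths then finds $P$.

To see why the family exists, consider a long gap between two stretches of $P$, together with the gaps that run alongside it. There are three possibilities. First, there may be many parallel gaps, each crossed by many short directed paths. Then $P$ could be rerouted at no extra cost, which we rule out. Second, there may be a gap on each side that is already easy to follow. We show that the stretches between these two gaps are the unique solution of a linear program that we can write down without knowing $P$. Third, the parallel gaps may close up into a ring, and then a cyclic version of the same linear program applies. The second case needs the most care. We cannot fence the stretches in completely, so the linear program allows them to leak out and cross other parts of $P$. Lemma~\ref{L:leak} shows that such leaks never help.

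We use several familiar ideas. Describing planar flows by face potentials is standard~\cite{KNK93}, and guessing the homology class of a solution is central to~\cite{S94,CS11}. Our rerouting lemma is a weighted relative of the irrelevant-vertex arguments in~\cite{AKK17,CMPP13}. Dynamic programming over separators that are defined by the unknown solution appears, for example, in~\cite{MP22}.

Section~\ref{S:prelim} contains the definitions. Section~\ref{S:reroute} proves the rerouting lemma, and Section~\ref{S:bundles} describes the linear program. Section~\ref{S:open} combines them to show that every gap is easy to follow. Section~\ref{S:algorithm} gives the dynamic program.

\section{Preliminaries}\label{S:prelim}
Let $G$ be the input graph. We assume that the terminals are distinct. The algorithm only outputs linkages that it has checked, so we also assume that a linkage exists. A quantity is {\em bounded} if it is at most a function of $k$ and of the parameters named in the statement at hand. Paths ignore the directions of arcs unless we call them directed.

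{\bf The graph $G^+$.}
Subdivide arcs so that the underlying graph is simple, and take a straight-line drawing in which the vertices have distinct $x$-coordinates. Draw a vertical line between every two consecutive vertices, and one on each side of the drawing. Add two isolated horizontal arcs, one above the drawing and one below, that cross all these lines. Make the ends of each new arc a source-sink pair, and increase $k$ by 2. Now wrap the picture around a horizontal tube and cap its ends. The lines become disjoint {\em circles} on a sphere.

Put a vertex wherever an arc crosses a circle. Extend the union of $G$ and the circles to a simple triangulation $\Delta$, subdividing each edge $O(1)$ times if necessary. Let $G^+$ be the barycentric subdivision of $\Delta$, and let $n$ be its number of vertices. Edges of $G^+$ that are parts of arcs are again called {\em arcs}. The other edges are {\em dummy edges}, and directed paths may not use them. From now on, vertices, edges and faces are those of $G^+$.

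Give the length of each original arc to one of its parts, and length zero to the others. If the arcs are $e_1,\dots,e_m$, replace each length $\ell(e_i)$ by $2^m\ell(e_i)+2^{i-1}$. Now all lengths are positive and different sets of arcs have different lengths. Let $P$ be the unique shortest linkage. It is also optimal for the original lengths.

{\bf Known subgraphs.}
The algorithm builds families of paths $\K_0\subseteq\K_1\subseteq\cdots$. Each is closed under taking subpaths, and $\K_q$ can be computed in polynomial time for each fixed $q$. The family $\K_0$ consists of the single edges, the paths in the circles, the paths in one fixed spanning tree, and the moats of Section~\ref{S:reroute}. The other families are defined in Section~\ref{S:bundles}.

A path is {\em pure} if it is contained in $P$, or if none of its edges and inner vertices belong to $P$. A subgraph is {\em $q$-known} if it is a union of at most $q$ pure paths from $\K_q$. In a surface that is mapped to the sphere, we use the same term for a union of at most $q$ lifts of such paths. Any two vertices of a connected $q$-known subgraph are joined in it by a path that is a concatenation of at most $q$ pure paths from $\K_q$. At most $4q$ edges of $P$ touch a $q$-known subgraph without belonging to it.

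{\bf Cells and rectangles.}
The linkage $P$ cuts the circles into {\em chords}. The ends of a chord are its {\em feet}. Cutting the sphere along $P$ and the chords leaves disks, which we call {\em cells}. There is at most one original vertex between consecutive circles, so each cell is bounded by at most three chords and $O(1)$ edges of $P$. Let $\Gamma$ be the graph whose nodes are the cells and whose edges are the chords. The complement of $P$ is a sphere with $k$ holes, so $\Gamma$ is connected and has cycle rank $k-1$.

Consider a path in $\Gamma$ with chords $r_0,\dots,r_h$. Suppose that each of the $h$ cells between these chords touches no terminal, and that its third chord, if any, is the only link to a tree of cells that touch no terminals. These cells and trees form a {\em rectangle}. It is a disk bounded by $r_0$, $r_h$, and two subpaths of $P$, called its {\em banks}. The chords $r_0,\dots,r_h$ are its {\em rungs}. The two banks may overlap in the sphere, so we treat a rectangle as an abstract disk that is mapped to the sphere. Any two rungs bound a {\em subrectangle}, and subrectangles are {\em separate} if no two of them share a rung.

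A rectangle is {\em $q$-open} if it contains a $q$-known path from its first rung to its last. There is a constant $q_0$ such that the boundary of every cell is $q_0$-known. In particular, consecutive rungs bound a $q_0$-open rectangle.

\begin{lemma}\label{L:split}
Every path in $\Gamma$ splits into $O(k)$ cells and $O(k)$ subpaths that define rectangles.
\end{lemma}
\begin{proof}
Repeatedly delete a leaf of $\Gamma$ that is not on the path and touches no terminal. The remaining graph has $O(k)$ leaves and cycle rank $k-1$, so it has $O(k)$ nodes of degree 3. Split the path at these nodes, at the cells that touch terminals, and at its two end cells. The third chord of any other cell on the path leads into a deleted tree.
\end{proof}

\begin{lemma}\label{L:greedy}
Suppose that among any $M$ separate subrectangles of $R$, at least one is $q$-open. Then $R$ is $q'$-open, where $q'$ is bounded in terms of $M$ and $q$.
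\end{lemma}
\begin{proof}
Assume $q\ge q_0$. From the first rung $r$, go to the last rung $r'$ such that $r$ and $r'$ bound a $q$-open rectangle. Advance two more rungs and repeat. In each complete round, the rectangle from $r$ to the rung after $r'$ is not $q$-open. These rectangles are separate, so there are at most $M$ rounds.
\end{proof}

{\bf Bands, rings and strips.}
A {\em band} consists of pairwise disjoint subpaths $A_a,\dots,A_{b+1}$ of $P$, called {\em lanes}, and rectangles $C_a,\dots,C_b$, called {\em corridors}. We picture the lanes as horizontal and numbered from top to bottom. Each lane is directed either rightward or leftward. The corridor $C_i$ has one bank on the lower side of $A_i$ and the other on the upper side of $A_{i+1}$. Each lane is the union of the banks on it, and the two banks on an inner lane overlap. Two corridors cannot share a cell, since they would then share a side of a lane. Thus a band is a disk embedded in the sphere.

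A {\em ring} is defined in the same way with indices modulo some $p\ge1$. It is an embedded annulus. A {\em strip} is either a band or a sequence of consecutive corridors in the universal cover of a ring. A strip of the second kind with $j$ corridors is embedded in the cyclic cover of $G^+$ of degree $j+2$, branched at one vertex on each side of the ring. This cover is again a triangulated sphere.

A band, ring or strip has {\em $M$ columns} if we have chosen $M$ subrectangles in each corridor, numbered from left to right, such that on every lane the banks with number $m$ lie strictly to the left of those with number $m+1$. Column $m$ consists of the subrectangles with number $m$. A {\em transversal} of consecutive corridors of a strip is a path that consists of one rung of each corridor and the subpaths of lanes joining their feet.

\section{Moats and rerouting}\label{S:reroute}
In this section we show that a wide band with many columns must contain an open rectangle.

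We first define the moats. Choose two disjoint paths of $\Delta$ that lie in circles. Cut the sphere along them, and take the universal cover of the resulting annulus. Choose a vertex $v$ of the lift of $\Delta$, and consider the subgraph induced by the vertices within $n$ edges of $v$. It has polynomial size. Let $U$ be the set of vertices within some directed distance from $v$, or to $v$, in this subgraph. Every triangle has either zero or two edges with exactly one end in $U$. Joining the midpoints of these edges through the centers of the triangles gives disjoint curves. A {\em moat} is a path in $G^+$ that is the projection of a piece of one of these curves. Up to translation of the cover there are polynomially many choices, so we can list all moats.

\begin{lemma}\label{L:moat}
Let $R$ be a rectangle with disjoint banks $A$ and $B$ that is not $1$-open. Then $R$ contains a directed path from $A$ to $B$, internally disjoint from $P$, of length at most $\min\{\ell(A),\ell(B)\}$.
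\end{lemma}
\begin{proof}
Cut along the two end rungs and lift $R$ to the universal cover. Each bank separates the cover, so every path from $A$ to $B$ in the cover has a subpath from $A$ to $B$ inside $R$. Suppose every directed path from $A$ to $B$ in $R$ is longer than $\ell(A)$. Let $U$ be the set of vertices within distance $\ell(A)$ from the first vertex of $A$. Then $U$ contains $A$ and misses $B$. Hence one of the curves around $U$ crosses $R$ from one end rung to the other. It avoids both banks, so it is a pure moat, a contradiction. For the bound $\ell(B)$, use distances to the last vertex of $B$.
\end{proof}

\begin{lemma}\label{L:reroute}
There are bounded $w$ and $N$ such that in every band with $w$ corridors and $N$ columns, some rectangle of some column is $1$-open.
\end{lemma}
\begin{proof}
Suppose not. We construct another linkage that is no longer than $P$.

{\bf Step 1: choosing what to keep.}
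List the left ends of the lanes from top to bottom, and then the right ends from bottom to top. Each piece of $P$ outside the band that starts at one of these ends leads to another end or to a terminal. The pieces of the first kind form a non-crossing matching. The {\em pattern} of the band records this matching, the terminals reached by the other ends, and the side and direction of every end.

Call an abstract pattern {\em valid} if it has equally many left and right ends, the $i$th left end and the $i$th right end from the top have the same direction, and joining them for every $i$ yields directed paths that pair its terminals correctly. The pattern of the band is valid.

By nesting, a pattern is an ordered forest with labels from a finite set. Kruskal's theorem~\cite{K60} states that every infinite sequence of finite ordered trees with such labels has a member that embeds in a later one, preserving labels, least common ancestors and left-to-right order. For two patterns with the same terminals, such an embedding shows that the first is obtained from the second by deleting matched pairs. So only finitely many valid patterns are minimal under deletion of matched pairs. Choose $w$ so that none of them has $w+1$ left ends.

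We can therefore delete a non-empty set of outside pieces and still have a valid pattern. Let the surviving left ends be on lanes $a_1<\dots<a_h$ and the surviving right ends on lanes $b_1<\dots<b_h$. Lanes $a_i$ and $b_i$ have the same direction. It suffices to join these ends in order by disjoint directed paths in the band, of total length at most that of the lanes.

{\bf Step 2: changing lanes.}
Let $\alpha(i,m)$ be the length of the smallest subpath of $A_i$ that contains the banks of column $m$. If $N$ is large, repeated use of the Erd\H{o}s--Szekeres theorem gives $(w+1)(2w+3)$ columns along which $\alpha(i,\cdot)$ is monotone for every $i$. Keep only these columns, and divide them into blocks of $2w+3$.

From left to right, we move one path in each block while the others stay on their current lanes. First we move the paths with $b_i>a_i$ in decreasing order of $i$. Then we move those with $b_i<a_i$ in increasing order of $i$. Whenever a path moves from lane $a$ to lane $b$, no other path is on these lanes or between them. The path crosses each corridor between $a$ and $b$ once, using Lemma~\ref{L:moat}. We pay for the crossings with unused parts of lanes in the same block.

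If $|a-b|=1$, take two columns $m<m'$ of the block. If $\alpha(b,m)\le\alpha(a,m')$, cross in column $m$ and pay with the part of lane $a$ in column $m'$. Otherwise, cross in column $m'$ and pay with the part of lane $b$ in column $m$.

If $|a-b|>1$, make the first crossing in the middle column of the block. On each intermediate lane, follow the direction of that lane to the next column, and cross the next corridor there. The first two and the last two columns of the block are unused on every intermediate lane. By monotonicity, one of these pairs pays for both crossings that touch the lane.

The resulting linkage is no longer than $P$ and omits a piece of $P$. This contradicts the uniqueness of $P$.
\end{proof}

We fix this value of $w$ for the rest of the paper.

\section{Bundles and shifts}\label{S:bundles}
We now describe how to compute parts of lanes by linear programming. Let $H$ be $G^+$ or one of its cyclic covers branched at two vertices. Orient the dummy edges arbitrarily. For a function $\delta$ on the faces of $H$, let $\partial\delta(e)$ be its value to the right of $e$ minus its value to the left of $e$. The circulations in $H$ are exactly the functions $\partial\delta$. We identify a set with its indicator function. For a lane $A_i$, let $\eps_i=1$ if it is directed rightward and $\eps_i=-1$ otherwise.

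A {\em bundle} in $H$ has the following parts.
\begin{itemize}
\item A non-empty subgraph $W$ that avoids the branch vertices, called the {\em wall}, and a union $D$ of faces of $W$, called the {\em domain}.
\item Sets $X_1,\dots,X_p$ of arcs in $D$ and not in $W$. Each $X_i$ consists of subpaths of a lane $A_i$ whose ends are in $W$.
\item Sets $B_1,\dots,B_{p-1}$ of faces of $H$ such that $\partial B_i=\eps_iX_i-\eps_{i+1}X_{i+1}$ on every edge that is in $D$ and not in $W$.
\end{itemize}
A {\em cyclic} bundle also has a set $B_p$, with $X_{p+1}=X_1$ and $\eps_{p+1}=\eps_1$.

Let $v$ be a vertex in $D$ and not in $W$. On the faces around $v$, choose an integer function $u_1$ with $\partial u_1=\eps_1X_1$ on the edges at $v$, and put $u_{i+1}=u_i-B_i$. These {\em local heights} are unique up to a common constant, and $\partial u_i=\eps_iX_i$ at $v$.

A {\em shift} is a tuple $\delta=(\delta_1,\dots,\delta_p)$ of real functions on the faces of $H$ that satisfies the following conditions, with $\delta_{p+1}=\delta_1$ in the cyclic case.
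\begin{itemize}
\item[(S1)] Each $\delta_i$ is zero outside $D$ and on every face with a vertex in $W$.
\item[(S2)] Each $Y_i=X_i+\eps_i\partial\delta_i$ is non-negative on arcs and zero on dummy edges.
\item[(S3)] For each set $B_i$, each vertex $v$ as above, and all faces $f,f'$ around $v$,
\[
(u_{i+1}+\delta_{i+1})(f)\le(u_i+\delta_i)(f').
\]
\end{itemize}
Informally, $Y_i$ is the new position of $X_i$, and (S3) keeps it strictly above $Y_{i+1}$. The {\em cost} of $\delta$ is $\sum_i\sum_e\ell(e)\,\eps_i\partial\delta_i(e)$. A bundle is {\em rigid} if zero is a shift and every other shift has positive cost. Zero will clearly be a shift of each bundle that we use.

Conditions (S2) and (S3) are difference constraints with integer bounds. Call a constraint {\em tight} if it holds with equality at $\delta=0$. If a tuple satisfies (S1) and the tight constraints, then a small positive multiple of it is a shift.

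\begin{lemma}\label{L:solver}
Given $\K_q$, we can compute in polynomial time a family $\K_{q+1}$ with the following property. Take any rigid bundle with $p\le q$, in a cover of degree at most $q$, whose wall is $q$-known and has at most $q$ faces. Then each $X_i$ is a union of at most $4q$ lifts of paths in $\K_{q+1}$.
\end{lemma}
\begin{proof}
Guess $H$, $W$, $D$, the signs, whether the bundle is cyclic, and the at most $4q$ edges of each $X_i$ that touch $W$. By routing in a spanning forest, compute a signed integer flow $F_i$ in $D$ that agrees with $X_i$ on the edges touching $W$ and is conserved at all vertices outside $W$. Its values are $O(q)$.

The difference $X_i-F_i$ is a circulation, so $X_i=F_i+\eps_i\partial g_i$ for an integer function $g_i$ with polynomially bounded values. This function is constant on the faces that touch any one component of $W$. Guess these constants. On the edges in $D$ and not in $W$, we have
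\[
\partial(B_i-g_i+g_{i+1})=\eps_iF_i-\eps_{i+1}F_{i+1}.
\]
So $B_i-g_i+g_{i+1}$ is determined on $D$ by one more constant for each face of $W$. Guess these too. We now know the functions $u_i-g_i$ around each vertex, up to a common constant.

In the variables $h_i=g_i+\delta_i$ on the faces of $D$, we have $Y_i=F_i+\eps_i\partial h_i$, and (S1)--(S3) involve only data that we know. Minimize $\sum_i\sum_e\ell(e)Y_i(e)$ subject to these constraints. If the guesses are correct, rigidity implies that the unique optimum has $Y_i=X_i$.

There are polynomially many guesses. Whenever some $Y_i$ is a union of disjoint paths, we record each of its subpaths that projects to a path in $G^+$. Let $\K_{q+1}$ consist of $\K_q$ and these projections.
\end{proof}

A ring is a cyclic bundle. Its wall is its boundary, its domain is its interior, $X_i$ is the part of $A_i$ off the wall, and $B_i=C_i$. A strip is a bundle in the same way, and we may take $u_i$ to be 1 below $A_i$ and 0 above it. A {\em move} of a strip is a shift in which the functions for the top and bottom lanes are zero.

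\begin{lemma}\label{L:taut}
Every ring is rigid. In a strip, every non-zero move with $\delta\ge0$ or $\delta\le0$ has positive cost.
\end{lemma}
\begin{proof}
First let $\delta$ be an integer shift of a ring or an integer move of a band. Fix an inner vertex $v$ and put $z_i=u_i+\delta_i$. The flow $Y_i$ touches $v$ exactly when $z_i$ is not constant around $v$. By (S3), $\max z_{i+1}\le\min z_i$. In a ring we have $z_{p+1}=z_1-1$, and in a band the first and last functions are 1 and 0. In both cases at most one of the flows touches $v$.

Nothing changes at the wall. So adding $\eps_i\partial\delta_i$ to each lane $A_i$ gives vertex-disjoint non-negative integer flows, each containing a directed path with the same ends as $A_i$. Substituting these paths for the lanes gives a linkage whose length exceeds $\ell(P)$ by at most the cost of $\delta$. If the cost is not positive, then this linkage is $P$, each $Y_i$ equals $X_i$, and $\delta=0$.

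If $\delta$ is real, choose $\theta$ uniformly from $[0,1)$. Then $\lfloor\delta+\theta\rfloor$ satisfies the same constraints and has expectation $\delta$. So a non-zero $\delta$ has positive cost.

Finally, let $\delta$ be a move of one sign in a strip that covers part of a ring. Extend it by zero to all faces and lanes of the universal cover. For a face $f$ and a lane $A_i$ of the ring, let $\bar\delta_i(f)$ be the sum of $\delta$ over all lifts of $f$ and all lifts of $A_i$. The slack of a constraint of the ring at zero is the sum of the corresponding slacks over the lifts of the lane. Hence every lift of a tight constraint is tight, and a small multiple of $\bar\delta$ is a shift of the ring. If $\delta\ne0$, then $\bar\delta\ne0$, because there is no cancellation. The tuples $\delta$ and $\bar\delta$ have the same cost, so this cost is positive.
\end{proof}

Let $L$ and $R$ be transversals of the same corridors, with the rung of $L$ weakly to the left of the rung of $R$ in each corridor. The {\em span} of the pair $(L,R)$ on a lane is the smallest subpath that contains all their feet on that lane. In the next lemma, one pair of transversals confines the lanes from above and another confines them from below. The two pairs need not touch, so they need not enclose any region.

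\begin{lemma}\label{L:leak}
Consider corridors $C_0,\dots,C_j$ of a strip, where $j\ge1$. Let $(L^+,R^+)$ be a pair of $q$-known transversals of $C_0,\dots,C_{j-1}$ whose rungs in $C_0$ bound a $q$-open rectangle. Let $(L^-,R^-)$ be a pair of $q$-known transversals of $C_1,\dots,C_j$ whose rungs in $C_j$ bound a $q$-open rectangle. Then on each of $A_1,\dots,A_j$, the intersection of the two spans is $q'$-known, where $q'$ is bounded in terms of $q$ and $j$.
\end{lemma}
\begin{proof}
In each of the two open rectangles, choose a $q$-known path between the end rungs that meets them only at its ends. Let $W$ consist of these two paths and the four transversals. It has a bounded number of faces. Let the domain be the whole cover $H$ that contains the strip. For $1\le i\le j$, let $X_i$ consist of the edges of $A_i$ that are in both spans and not in $W$. For $1\le i<j$, let $B_i$ consist of the faces of $C_i$ that lie between the rungs of both pairs. This is a bundle. By Lemma~\ref{L:solver}, it suffices to prove that it is rigid.

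Consider a vertex outside $W$. If it touches some $X_i$ or $B_i$, then the local heights of the bundle are those of the strip. Otherwise they can all be taken to be zero. So for $1\le i<j$, every constraint (S3) that is tight for the strip is also tight for the bundle.

If $\delta$ is a shift, then so are $\max\{\delta,0\}$ and $\min\{\delta,0\}$, and their costs add up to the cost of $\delta$. By symmetry between up and down, it suffices to show that a shift $\delta\ge0$ with non-positive cost is zero. After scaling, we may assume that $\delta\le1$.

Let $Z$ consist of the faces of $C_0,\dots,C_{j-1}$ that lie between $L^+$ and $R^+$ and below the path chosen in $C_0$. Let $Z_i$ be the part of $Z$ above $A_i$. The boundary of $Z_i$ is contained in $W\cup A_i$. Define $\delta'_i$ to equal $\delta_i$ on $Z_i$ and zero elsewhere, and put $\delta'_0=\delta'_{j+1}=0$. We claim that $\delta'$ is a move of the strip $C_0,\dots,C_j$, and that for every edge $e$,
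\begin{equation}\label{E:dominate}
\eps_i\partial\delta'_i(e)\le\eps_i\partial\delta_i(e).
\end{equation}

Condition (S1) is clear. If $e$ is not in $A_i$, then the left side of (\ref{E:dominate}) is either zero or equal to the right side, and the right side is non-negative on arcs and zero on dummy edges. If $e$ is in $A_i$, let $f$ and $f'$ be the faces above and below it. The left side is then $-\delta'_i(f)$, which lies in $[-1,0]$. If $e\notin X_i$, the right side is non-negative. If $e\in X_i$, then $f\in Z_i$ and the right side is $\delta_i(f')-\delta_i(f)\ge-\delta'_i(f)$. This proves (\ref{E:dominate}) and (S2).

For (S3), we need only consider a tight constraint of the strip with $\delta'_{i+1}(f)>0$. Then $f\in Z_{i+1}$ and the vertex $v$ is not in $W$. Tightness gives $u_i(f')=u_{i+1}(f)=0$, so $f'$ is above $A_i$. It follows that $i\ge1$ and $f'\in Z_i$. The same constraint is tight for the bundle, so
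\[
\delta'_{i+1}(f)=\delta_{i+1}(f)\le\delta_i(f')=\delta'_i(f').
\]

Thus $\delta'$ is a move, and by (\ref{E:dominate}) its cost is not positive. Lemma~\ref{L:taut} gives $\delta'=0$. Now (\ref{E:dominate}) says that $\eps_i\partial\delta_i\ge0$ everywhere. All arc lengths are positive and the cost of $\delta$ is not, so $\partial\delta_i=0$ for all $i$. Hence $\delta=0$.
\end{proof}

\section{Every rectangle is open}\label{S:open}
We first use Lemma~\ref{L:leak} to construct known transversals. We then treat rectangles that lie in a wide band or a ring, and finally reduce the general case to these two.

\subsection{Staircases}
A {\em $q$-ladder} in a strip is a choice of rungs in each corridor such that consecutive chosen rungs bound a $q$-open rectangle. For example, the set of all rungs is a $q_0$-ladder. In this subsection we use only chosen rungs. We write $c^+$ and $c^-$ for the rungs just after and just before $c$ in its corridor. Order the feet on each lane from left to right, breaking ties arbitrarily.

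A transversal is {\em rightward} if on each of its inner lanes, the foot of the upper rung precedes the foot of the lower rung. The {\em descent} from a rung is the rightward transversal built downward by always taking the first possible rung. The {\em ascent} from a rung is the rightward transversal built upward by always taking the last possible rung. Both depend monotonically on the starting rung.

Let $c_0$ and $c_j$ be rungs of $C_0$ and $C_j$. Suppose that the descent from $c_0$ ends at $c_j$ and the ascent from $c_j$ ends at $c_0$. Then we call both transversals {\em staircases}. Equivalently, the descent from $c_0$ is a staircase if the descent from $c_0^+$ ends at a different rung. Descending from any rung and then ascending again produces a staircase. Leftward descents, ascents and staircases are defined by reflection.

The constructions below take a bounded number of steps, each to a neighboring rung of the same corridor or of an adjacent one. Such a step passes at most one whole column, unless it jumps over omitted rungs. We will only omit rungs between two given transversals. We call a rung or transversal {\em central} if there are so many columns on each side of it that these constructions do not run out of rungs. The number of columns needed depends only on the number of corridors.

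\begin{lemma}\label{L:stair}
Every central staircase of corridors $C_0,\dots,C_j$ in a $q$-ladder is $q'$-known, where $q'$ is bounded in terms of $q$ and $j$.
\end{lemma}
\begin{proof}
We use induction on $j$, for rightward and leftward staircases together. For $j=0$ a staircase is a chord. Let $j\ge1$. By symmetry, it suffices to consider a rightward descent $c_0,\dots,c_j$. Let $d_0,\dots,d_j$ be the corresponding ascent, so that $c_i\le d_i$, with equality at both ends.

The descent from $c_0^+$ avoids $c_{j-1}$, since it avoids $c_j$. So $L^+=(c_0,\dots,c_{j-1})$ is a staircase. Similarly, $R^-=(d_1,\dots,d_j)$ is a staircase. Both are known by induction.

We define $R^+=(e_0,\dots,e_{j-1})$ as follows. Start at $e_0=c_0^+$ and follow the leftward descent. If it reaches one of the rungs $d_i$, follow $R^-$ from there on. If $e_{i-1}>d_{i-1}$, then the foot of $d_i$ precedes that of $e_{i-1}$, by the definition of the ascent. Hence $e_i\ge d_i$ for all $i$. On the other hand, the leftward descent from $c_0$ is strictly to the left of $c_i$ for all $i\ge1$. So the leftward descents from $e_0$ and from $e_0^-=c_0$ do not merge along the first part of $R^+$. That part is therefore a leftward staircase, and $R^+$ is known by induction.

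Rotating the picture by $180^\circ$ gives a known transversal $L^-$ of $C_1,\dots,C_j$ that ends at $c_j^-$ and lies weakly to the left of $c_1,\dots,c_j$. Apply Lemma~\ref{L:leak} to these four transversals.

The only part of the descent not yet accounted for is the subpath of $A_j$ from the foot of $c_{j-1}$ to the foot of $c_j$. It lies in the span of $(L^-,R^-)$, because the foot of $c_j^-$ precedes that of $c_{j-1}$. If $j=1$, it also lies in the span of $(L^+,R^+)=(c_0,c_0^+)$. If $j\ge2$, its part up to the foot of $d_{j-1}$ lies in the span of $(L^+,R^+)$, and the rest lies in $R^-$. In both cases it is known.
\end{proof}

\subsection{Wide bands and rings}
\begin{lemma}\label{L:wide}
Let $T$ and $T'$ be disjoint central $q$-known transversals of corridors $C_{-w},\dots,C_w$ of a strip. Suppose that the part of these corridors strictly between $T$ and $T'$ is mapped injectively to the sphere. Then every subrectangle of $C_0$ between $T$ and $T'$ is $q'$-open, where $q'$ is bounded in terms of $q$.
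\end{lemma}
\begin{proof}
Assume $q\ge q_0$, and call a rectangle {\em closed} if it is not $q$-open. Suppose that $C_0$ has $M$ separate subrectangles between $T$ and $T'$ that are not $q_1$-open. By Lemma~\ref{L:greedy}, it suffices to derive a contradiction for some bounded $M$ and $q_1\ge q$.

We maintain corridors $C_a,\dots,C_b$, with $a\le0\le b$, and a system of columns in them whose rectangles are closed and lie between $T$ and $T'$. The rectangles in $C_0$ will always be among the given ones. Initially $a=b=0$. A closed rectangle cannot have a bank contained in $T$ or $T'$. So after we discard the first and last columns, all banks lie strictly between $T$ and $T'$.

To extend upward, divide the columns into many long blocks. For each block, consider the smallest subrectangle of $C_{a-1}$ whose lower bank contains all the banks of that block on $A_a$. It lies between $T$ and $T'$. There are two cases.
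\begin{itemize}
\item If one of these rectangles is $q$-open, keep only its block and stop extending upward.
\item Otherwise each of them has an inner rung, whose foot lies within the extent of its block. So the lower bank of the rectangle for block $\beta$ lies within the extent of blocks $\beta-1$, $\beta$ and $\beta+1$. Keep one column from each of blocks $2,5,8,\dots$, add the new rectangle to it, and decrease $a$ by 1.
\end{itemize}
Extend downward in the same way. Each step leaves at least $m$ columns if it starts with at least $3m^2+2$. So if $M$ is large, we can take $w+2$ steps and keep at least $\max\{N,2w+1\}+2$ columns. If we ever have $w$ corridors, they form a band by injectivity, which contradicts Lemma~\ref{L:reroute}. Hence the process stops on both sides with fewer than $w$ corridors. Keep $2w+1$ columns.

Let $c$ and $c'$ be the left and right rungs of the $q$-open rectangle in $C_{a-1}$. Form a $q$-ladder in $C_{a-1},\dots,C_b$ by omitting the rungs between $c$ and $c'$. A descent in either direction advances by at most one of our columns in each corridor. So both descents from $c$ stay to the left of the middle column, and both descents from $c'$ stay to its right. The rightward descent $L^+$ from $c$ and the leftward descent $R^+$ from $c'$ are therefore staircases, and they are known by Lemma~\ref{L:stair}. The $q$-open rectangle in $C_{b+1}$ gives $L^-$ and $R^-$ in the same way.

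The banks of the middle column lie in the spans of both pairs. By Lemma~\ref{L:leak}, they are $q_1$-known for some $q_1$ that depends only on $q$ and $w$. So one of the given rectangles is $q_1$-open, a contradiction.
\end{proof}

\begin{lemma}\label{L:middle}
There are bounded $N'$ and $q$ with the following property. Take a band with corridors $C_{-w},\dots,C_w$, or a ring with at most $2w+1$ corridors, that has $N'$ columns. Then the rectangle of the middle column in $C_0$ is $q$-open.
\end{lemma}
\begin{proof}
We use the ladder of all rungs. In a band, take staircases near columns $N'/4$ and $3N'/4$, and apply Lemmas~\ref{L:stair} and~\ref{L:wide}.

Now consider a ring with $p$ corridors. We first find a known cycle that goes around the ring near column $N'/4$. Let $\tau$ be the translation of the universal cover that takes $C_i$ to $C_{i+p}$. Let $S$ be a staircase of $C_{-w-p},\dots,C_w$ near that column. If $S$ meets $\tau S$, then a subpath of $S$ projects to a closed walk that winds once around the ring.

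Otherwise one of $S$ and $\tau S$ lies entirely to the left of the other in $C_{-w},\dots,C_w$. Say $S$ is on the left; the other case is symmetric. If a point $x$ of these corridors is to the left of $\tau S$, then $\tau^{-1}x$ is to the left of $S$. Repeating this argument shows that $\tau^{-m}x$ is to the left of $S$ for every $m\ge1$ for which it lies in these corridors. So the part strictly between $S$ and $\tau S$ is mapped injectively. By Lemma~\ref{L:wide}, the rungs of $S$ and $\tau S$ in $C_0$ are joined by a known path in the rectangle between them. Together with the part of $S$ from $C_{-p}$ to $C_0$, this again gives a closed walk that winds once around the ring.

The walk is a concatenation of a bounded number of known paths. If it repeats a vertex, split it there and keep a part with non-zero winding number. This does not increase the number of paths. We end with a known simple cycle that separates the two boundaries of the ring and stays within a bounded number of columns of column $N'/4$.

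Find a second such cycle near column $3N'/4$. Use the two cycles as the wall of a cyclic bundle, whose domain is the annulus between them and whose sets $X_i$ and $B_i$ are inherited from the ring. Every shift of this bundle is a shift of the ring, so the bundle is rigid by Lemma~\ref{L:taut}. By Lemma~\ref{L:solver}, the parts of the lanes between the cycles are known. They include the banks of the middle column.
\end{proof}

\subsection{Widening a rectangle}
\begin{lemma}\label{L:widen}
There is a bounded $M$ with the following property. Given $M$ separate subrectangles of a rectangle, there is a band or ring as in Lemma~\ref{L:middle} in which the columns of $C_0$ are among the given subrectangles.
\end{lemma}
\begin{proof}
We add corridors one at a time, discarding columns as we go. Each step leaves a number of columns that tends to infinity with the number it starts with. Thus it suffices to describe how to add one corridor at the top of a band. The bottom is symmetric. We start with a single lane, namely the lower bank of the given rectangle, and apply Step 2 with the given rectangle as the new corridor.

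{\bf Step 1: finding a new corridor.}
Suppose there are $m$ columns. Mark one edge in each of their banks on the top lane, and mark the cell above each marked edge. This marks $\Omega(m)$ cells. A spanning tree of $\Gamma$ has maximum degree 3. It therefore has a path with $\Omega(\log m)$ inner nodes that are marked or have a marked node in the subtree hanging from them. By Lemma~\ref{L:split}, some rectangle $C$ contains $\Omega(k^{-1}\log m)$ of these nodes. So one bank of $C$ runs along the upper side of many marked edges, with a foot of a rung of $C$ between any two of them.

Divide these marked edges into consecutive groups of five. For each group, take a rung of $C$ between the first two edges and a rung between the last two. The subrectangle that they bound has a bank containing the whole bank of the third edge's column. Add this subrectangle to that column, and discard all columns that receive no subrectangle.

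{\bf Step 2: removing overlaps.}
Let $A'$ be the upper bank of $C$. It may meet the old lanes. Divide the columns into many long blocks. If, after restricting all corridors to some block, $A'$ is disjoint from the old lanes, then we have a band with one more corridor.

Otherwise, there are a lane $A_i$ and many blocks $\beta_1<\beta_2<\cdots$ such that the parts of $A'$ and $A_i$ in block $\beta_h$ share a point $z_h$. The subpath of $P$ through these points belongs to both $A'$ and $A_i$, with the same left-to-right order. The sphere is orientable and $C$ lies below $A'$, so $C$ lies on the lower side of $A_i$.

We claim that $A_i$ is the bottom lane. If not, take a rung of $C$ in block $\beta_3$. Its upper foot lies between $z_2$ and $z_4$, and hence on the upper bank of $C_i$. So this chord lies in $C_i$, and its other end is on the lower side of $A_i$ or the upper side of $A_{i+1}$. But its other end is on the upper side of the top lane, a contradiction.

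Now keep one column from each of $\beta_2,\beta_4,\dots,\beta_{2N'}$, and trim the corridors to the first and last of these columns. What remains of $A'$ is contained in the old bottom lane, so it misses the other lanes. On the bottom lane, the points $z_1,z_3,z_5,\dots$ separate the columns. We have a ring with $N'$ columns, and we stop.
\end{proof}

\begin{theorem}\label{T:open}
There is a bounded $q$ such that every rectangle is $q$-open and any two vertices of $G^+$ are joined by a $q$-known path.
\end{theorem}
\begin{proof}
The first statement follows from Lemmas~\ref{L:widen}, \ref{L:middle} and~\ref{L:greedy}. For the second, follow the fixed spanning tree from each of the two vertices until it first meets $P$. This gives pure paths to the boundaries of two cells. By Lemma~\ref{L:split}, these cells are joined by a sequence of $O(k)$ cells and rectangles. We cross each cell along its boundary and each rectangle along a known path.
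\end{proof}

\section{The algorithm}\label{S:algorithm}
Fix $q$ as in Theorem~\ref{T:open}, and let $K=6q+8$. A {\em region} is a closed disk in $G^+$ whose boundary cycle is a concatenation of at most $K$ paths from $\K_q$. The region is {\em good} if these paths can be chosen to be pure. There are polynomially many regions.

\begin{lemma}\label{L:regions}
Every good region $D$ with more than one face is split into two good regions by a concatenation of at most $2q+1$ pure paths from $\K_q$.
\end{lemma}
\begin{proof}
Suppose that the boundary of $D$ consists of $K'$ pure paths. If $K'\le K-4$, take a face of $D$ with an edge on the boundary. One or two of its other edges form a path across $D$, and both resulting regions are good.

Otherwise, number the boundary paths cyclically, and label each boundary vertex with the number of the path that contains the edge leaving it. From each interior vertex, follow a $q$-known path until it first meets the boundary, and copy the label found there. Suppose that on every edge of $D$ the labels had cyclic distance less than $K'/3$. Then the signed differences around each triangle would sum to zero, while those around the boundary sum to $K'$. This is impossible, so some inner edge has labels at distance at least $K'/3$.

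This edge and the two paths from its ends contain a path across $D$ between the corresponding boundary vertices. It is a concatenation of at most $2q+1$ pure paths. Each side of it is bounded by at most $2K/3+1+(2q+1)\le K$ pure paths.
\end{proof}

We keep a table indexed by a region $D$ and a list of at most $K+k$ ordered pairs of vertices of $D$. A set of arcs is {\em feasible} for this index if it consists of directed paths joining the pairs, such that all their edges and inner vertices are in the interior of $D$ and no inner vertex of one path lies on another. Feasibility is easy to check. The algorithm is as follows.
\begin{enumerate}
\item Build $G^+$ and $\K_q$.
\item Process the regions in increasing order of their number of faces. For each index, try every union of at most two entries for smaller regions and at most $K$ paths from $\K_q$. Store the shortest feasible union.
\item Return the shortest linkage that is the union of one entry and at most three arcs.
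\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Since $q$ is bounded, the algorithm runs in polynomial time.

Let $D$ be a good region, and let $P_D$ be the set of arcs of $P$ in its interior. Cut $P_D$ into paths at the boundary of $D$. These paths end at terminals or at the ends of boundary paths, so there are at most $K+k$ of them. Replacing $P_D$ by any feasible set for the same index gives a linkage. Hence $P_D$ is the unique shortest feasible set for this index.

We show by induction that the table stores $P_D$. If $D$ is a face, then $P_D$ is empty. Otherwise, Lemma~\ref{L:regions} splits $D$ into good regions $D_1$ and $D_2$. Then $P_D$ is the union of $P_{D_1}$, $P_{D_2}$, and those pieces of the splitting path that lie in $P$. Step 2 tries this union.

Finally, the complement of a single face is a good region, so Step 3 finds $P$.
\end{proof}

\subsection{Discussion}
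The exponent of the running time is a computable function of $k$. A suitable $w$ can be found by testing the finitely many patterns of each size in turn, and all other constants follow from $w$. The exponent is enormous, and we do not know whether the problem can be solved in $f(k)\,n^{O(1)}$ time.

Schrijver's algorithm allows each path to have its own set of permitted arcs. Our proof does not extend to this setting, or to a separate length function for each path, because Lemma~\ref{L:reroute} may hand a piece of one path to another. It also needs unit vertex capacities. With larger capacities the paths may cross, and then they no longer form lanes.

\end{document}
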